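# Radial solutions decide the Liouville property for Pucci and $m$-Laplace equations with gradient terms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Q$ be the $m$-Laplacian or a Pucci extremal operator ($m=2$). We prove that $-Qu=u^p+M|\nabla u|^{mp/(p+1)}$ has a positive entire solution if and only if it has a radial one, and that this happens exactly when $M\le M^*$ for a single threshold $M^*$. If $M=M^*$ and $p$ exceeds the Serrin exponent, every positive entire solution is radial. No boundedness, decay or energy assumption is made. In particular, the theorems of Gidas–Spruck and Caffarelli–Gidas–Spruck hold for Pucci's operators, with the Felmer–Quaas exponents. The reduction to radial solutions extends to nonlinearities without scale invariance.

## 1. Introduction

Let $N\ge2$ and $\theta(s)=\alpha s^+-\beta s^-$, where $\alpha,\beta>0$. For a symmetric matrix $W$ with eigenvalues $\mu_i$, put $\mathcal M(W)=\sum\theta(\mu_i)$. We treat two classes of operators.

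* **(L)** $Qu=\Delta_mu$, with $m>1$ and $\alpha=\beta=1$. Solutions are $C^1$ weak solutions.
* **(P)** $Qu=\mathcal M(D^2u)$, with $m=2$. Solutions are $C^2$. The choices $(\alpha,\beta)=(\Lambda,\lambda)$ and $(\lambda,\Lambda)$ give Pucci's operators $\mathcal M^+_{\lambda,\Lambda}$ and $\mathcal M^-_{\lambda,\Lambda}$.

Our main equation is
$$-Qu=u^p+M|\nabla u|^q,\qquad p>m-1,\quad q=\frac{mp}{p+1},\quad M\in\mathbb R. \tag{1}$$
Set
$$\gamma=\frac m{p-m+1},\qquad k=\frac{\beta(N-1)}{\alpha(m-1)}-1 .$$
Equation (1) is invariant under $u\mapsto\rho^\gamma u(\rho\,\cdot)$. If $k>0$, then $|x|^{-k}$ is the fundamental solution of $Q$, and $k>\gamma$ means that $p$ exceeds the Serrin exponent. Put $p_S=\frac{N(m-1)+m}{N-m}$ if $m<N$, and $p_S=\infty$ otherwise.

### Known results

**Pucci's operators, $M=0$.** Let $\tilde N_\pm=(\lambda/\Lambda)^{\pm1}(N-1)+1$, so that $k=\tilde N_\pm-2$. Suppose $N\ge3$ and $\tilde N_\pm>2$. Cutrì and Leoni [CL] excluded positive supersolutions for $p\le\tilde N_\pm/(\tilde N_\pm-2)$. Felmer and Quaas [FQ] found exponents $p^*_\pm>\tilde N_\pm/(\tilde N_\pm-2)$ such that a positive *radial* entire solution exists exactly when $p\ge p^*_\pm$. At $p=p_\pm^*$ it is asymptotic to a positive multiple of $r^{2-\tilde N_\pm}$. The nonradial problem is recorded as open in [MNP], and I know of no later solution. Neither the Kelvin transform nor the usual integral identities are available for it.

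**The $m$-Laplacian, $M=0$.** Nonexistence for $p<p_S$ is due to Gidas–Spruck [GS] and Serrin–Zou [SZ]. The classification at $p=p_S$ is due to Caffarelli–Gidas–Spruck [CGS] for $m=2$, and in full generality to Zhang [Z].

**The $m$-Laplacian, $M\ne0$.** For $m=2$, nonexistence was proved in [BGV1] for large $M$, and for small $|M|$ if $p<p_S$. Ma, Wu and Zhang [MWZ] then covered all $M>0$ when $p\le p_S$. For general $m$, Filippucci, Sun and Zheng [FSZ] treated large $M$ or restricted ranges of $p$, and Wu and Zhang [WZ] treated small $|M|$. Even for radial solutions with $m=2$, the analysis in [BGV2] leaves an undecided interval between a minimal and a maximal transition value of $M$.

### New results

**Theorem 1.** There is a real number $M^*=M^*(Q,N,p)$ with the following properties.

1. Equation (1) has a positive solution in $\mathbb R^N$ if and only if $M\le M^*$. In that case it has a radial one, $U(|x|)$, with $U(0)=1$.
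2. If $M>M^*$, every positive solution in any domain $\Omega$ satisfies
$$u^{1/\gamma}+|\nabla u|^{1/(\gamma+1)}\le \frac{C(Q,N,p,M)}{\operatorname{dist}(x,\partial\Omega)}.$$
3. Let $k>\gamma$. Then $M^*$ is the only value of $M$ for which $r^kU(r)$ has a finite positive limit at infinity. For $M=M^*$, every positive solution in $\mathbb R^N$ equals $\rho^\gamma U(\rho|x-x_0|)$ for some $\rho>0$ and $x_0\in\mathbb R^N$.

The radial results of [FQ] give $M^*<0$ for $p<p_\pm^*$ and $M^*=0$ for $p=p^*_\pm$. This settles the nonradial problem.

**Corollary 2.** Let $N\ge3$ and $\tilde N_\pm>2$. The equation $\mathcal M^\pm_{\lambda,\Lambda}(D^2u)+u^p=0$ has no positive solution in $\mathbb R^N$ if $1<p<p^*_\pm$. If $p=p^*_\pm$, its positive solution is unique up to translation and scaling, and is radial.

In case (L) with $M=0$, positive radial entire solutions exist exactly for $p\ge p_S$, and they decay like $r^{-k}$ exactly for $p=p_S$ (see [GV]). Hence:

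**Corollary 3.** For $Q=\Delta_m$, the number $M^*$ has the sign of $p-p_S$. In particular, (1) has no positive entire solution for any $m>1$, $m-1<p\le p_S$ and $M>0$.

We also consider
$$-Qu=f(u,|\nabla u|) \tag{2}$$
under the following hypothesis, which the right side of (1) satisfies.

**(F)** The function $f(t,g)$ is locally Hölder on $[0,\infty)^2$ and $C^1$ on $(0,\infty)^2$, with $f(t,0)>0$ for $t>0$. As $g\to0$, we have $f_t=O(1)$ and $gf_g\to0$, locally uniformly in $t>0$. For bounded $t$,
$$-C(g^{m-1}+g^m)\le f\le C(1+g^m).$$

**Theorem 4.** In each of the following cases, (2) has a positive entire solution if and only if it has a radial one.

* (a) $f$ satisfies (F), and $f=t^p+Mg^q+o(t^p+g^q)$ as $t+g\to\infty$, with $M>M^*$.
* (b) $Q=\Delta_m$ and $f=t^p+Mg^s$, with $M>0$, $s>q$ and $p>\max\{m-1,1\}$.

For $Q=\Delta_m$ and $p<p_S$, case (a) includes $f=t^p+cg^s$ with $c>0$ and $0<s<q$. Thus the reduction applies in all three regimes of the gradient exponent considered in [FSZ].

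### Method and credit

We compare $|\nabla u|$ with the slope of a radial solution at the same height. Radial solutions in a slightly larger real dimension are strict barriers for this comparison, and we slide through a family of them.

Gradient comparison with a one-dimensional model goes back to Modica, Kröger and Bakry–Qian; see [BQ]. Radial models are used for overdetermined problems in [ABM, EM]. Our two-point argument is in the spirit of Ishii–Lions and of [AX]. In the classification we first treat solutions attaining their maximum and then blow down. This plan is also followed in [Z, WYZ], where explicit auxiliary functions are available.

## 2. Preliminaries

In Sections 2 and 3, $f$ satisfies (F). Where $\nabla u\neq0$ we have
$$Qu=|\nabla u|^{m-2}F_e(D^2u),\qquad F_e(W)=\mathcal M(W)+(m-2)W[e],\qquad e=\pm\frac{\nabla u}{|\nabla u|},$$
where $W[\xi]=\langle W\xi,\xi\rangle$. The operator $F_e$ is Lipschitz, uniformly elliptic and positively homogeneous. In a frame with first vector $e$,
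$$F_e(\operatorname{diag}(s,W'))=(m-1)\theta(s)+\mathcal M(W').$$

We use the standard interior estimates of [T, CC]. Local bounds on $u$ and $Qu$ give local $C^{1,\sigma}$ bounds. Solutions of (2) also satisfy $C^{2,\sigma}$ bounds: everywhere in case (P), and where $u$ and $|\nabla u|$ are bounded away from zero in case (L). In particular, solutions with locally bounded values and gradients subconverge in $C^1_{\rm loc}$ to solutions. This remains true when $f$ varies and converges locally uniformly.

For real $n\ge N$, the radial equation in dimension $n$ is
$$(m-1)\theta(V'')=\beta\frac{n-1}{r}\,g-g^{2-m}f(V,g),\qquad g=-V'>0. \tag{$R_n$}$$
The *slope function* of $V$ is defined by $\phi_V(V(r))=g(r)$. We say that $V$ *crosses* if it reaches $0$ at a finite radius with $0<g<\infty$.

**Lemma 5.** For $a>0$ there is a solution $U_a^n$ of $(R_n)$ with $U_a^n(0)=a$ and $g^{m-1}\sim f(a,0)r/(\beta n)$ as $r\to0$. It either crosses or is positive for all $r$. It depends continuously on $(a,n)$ and, for $n=N$, on $f$ under locally uniform convergence. Crossing is an open condition, and the slope functions of crossing solutions vary continuously down to height $0$. The same statements hold for solutions with data $V(r_1)>0>V'(r_1)$ at some $r_1>0$.

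*Proof.* Write $g^{m-1}=rz$ and $V=a-\int_0^rg$. Near $r=0$, solve
$$z(r)=\beta^{-1}\int_0^1s^{n-1}f(V(rs),g(rs))\,ds .$$
By (F), the right side is a contraction near the constant $f(a,0)/(\beta n)$ on a short interval, locally uniformly in $(a,n)$. The fixed point has $(g^{m-1})'\to f(a,0)/(\beta n)$. So $V''<0$ near $0$, and $(R_n)$ holds.

For $n=N$, every radial solution of (2) with central value $a$ satisfies this integral equation near $0$. In case (P) this is because its Hessian at $0$ is a negative multiple of $I$. Such a solution is therefore unique. Since $(g^{m-1})'\le C$ while $g\le1$, compactness and uniqueness give continuity in $f$ near $0$.

Away from $0$, standard ODE theory applies while $V,g>0$. By (F), $(\log g)'\ge-C(1+g)$, and $(\log g)'\le Cg$ when $g\ge1$. As $\int g\le a$, the function $\log g$ is bounded on bounded intervals away from $0$. This gives the dichotomy. Finally, $d\phi_V/dt$ is bounded while $\phi_V$ stays in a compact subset of $(0,\infty)$. Hence closeness to a crossing solution down to a small height persists down to height $0$. ∎

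We write $\phi_a^n$ for the slope function of $U_a^n$, and omit $n$ when $n=N$. If $U_a$ does not cross, we call it a *ground state*.

**Lemma 6.** Let $f=t^p+\chi(g)$ satisfy (F), with $\chi\ge0$ nondecreasing, and put $t_a=(1-1/N)^{1/p}a$. There is $c>0$, independent of $a$ and $\chi$, such that if $\chi(ca^{1+1/\gamma})>(N-1)a^p$, then $U_a$ crosses and $\phi_a\ge ca^{1+1/\gamma}$ on $[0,t_a]$.

*Proof.* As long as $U_a''<0$, the function $g$ increases and $\beta(r^{N-1}g^{m-1})'=r^{N-1}f$. Hence
$$U_a^p\le\beta Ng^{m-1}/r\le a^p+\chi(g).$$
If the height $t_a$ is reached during this phase, then $rg\ge a-t_a$ there. So $g\ge ca^{(p+1)/m}=ca^{1+1/\gamma}$ there.

At a first zero of $U_a''$ we would have $U_a^p+\chi(g)\le(1-1/N)(a^p+\chi(g))$. This gives $U_a\le t_a$ and $\chi(g)\le(N-1)a^p$, contrary to the hypothesis. So $U_a$ is concave, and the lemma follows. ∎

## 3. The comparison principle

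The following lemma is the key step. It uses only two derivatives of $u$.

**Lemma 7.** Let $n>N$, and let $V>0$ solve $(R_n)$ on $[r_1,r_2]\subset(0,\infty)$. Let $u=V(w)$ solve (2) in an open set $D$, where $w:D\to[r_1,r_2]$. Suppose that, for some $\delta>0$, we have $|\nabla w|\le1-\delta$ within distance $\delta$ of $\partial D$. Then $\sup_D|\nabla w|\ne1$.

*Proof.* Suppose the supremum is $1$. For $L<1$ close to $1$, consider
$$\Phi(x,y)=w(y)-w(x)-Ld-d^4,\qquad d=|x-y|,$$
on pairs with $[x,y]\subset D$. Its supremum is positive. If $\Phi(x,y)>0$, then
$$0<d^3<1-L,\qquad Ld<w(y)-w(x)\le d, \tag{3}$$
and $[x,y]$ contains a point where $|\nabla w|>L$. Hence $B_{\delta/2}(x)\subset D$ and $d<\delta/4$.

Translate a maximizing sequence and pass to a limit solution. We may then assume that $\Phi$ has a positive interior local maximum at $(x,y)$, and that (3) holds. Below, all asymptotics are as $L\uparrow1$, so that $d\to0$.

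Put $e=(y-x)/d$ and $\ell=L+4d^3\to1$. Then $\nabla w(x)=\nabla w(y)=\ell e$. The Hessians $W_x,W_y$ of $w$ at the two points are therefore bounded independently of $L$. Write $\xi=(\xi_1,\xi')\in\mathbb Re\oplus e^\perp$. The second-order condition gives
$$W_y[\eta]-24d^2\eta_1^2\le W_x[\xi]+24d^2\xi_1^2+\frac\ell d|\eta'-\xi'|^2\qquad\text{for all }\xi,\eta. \tag{4}$$

Define
$$K[\xi']=\inf_{\xi_1}\big(W_x[\xi]+24d^2\xi_1^2\big).$$
By (4), this is a finite quadratic form on $e^\perp$, lying between the restrictions of $W_y$ and $W_x$. So $K$ is bounded. Minimize (4) over $\xi_1$ and take $\xi'=(I-\frac d\ell K)\eta'$. Together with the definition of $K$, this yields
$$W_x\ge\operatorname{diag}(0,K)-o(d)I,\qquad W_y\le\operatorname{diag}(0,K-dK^2)+o(d)I. \tag{5}$$

Let $\kappa_2,\dots,\kappa_N$ be the eigenvalues of $K$. Put $\vartheta(s)=-\theta(-s)=\beta s^+-\alpha s^-$ and
$$H(r,\ell)=\frac{(m-1)\ell^2\,\theta(V'')+(\ell g)^{2-m}f(V,\ell g)}{g}.$$
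Although $\theta$ may have a corner, $\theta(V'')$ is $C^1$ by $(R_n)$. Thus $H$ is $C^1$, and $H(r,1)=\beta(n-1)/r$.

At both points, $D^2u=\ell^2V''e\otimes e-gD^2w$. Equation (2), ellipticity and (5) give
$$\sum\vartheta(\kappa_i)\le H(w(x),\ell)+o(d),\qquad \sum\vartheta(\kappa_i-d\kappa_i^2)\ge H(w(y),\ell)-o(d).$$
Pass to a subsequence along which $w(x)\to r_0$ and the $\kappa_i$ converge. The second inequality gives, in the limit,
$$\sum\kappa_i^+\ge\frac{n-1}{r_0}.$$
Subtracting the two inequalities, dividing by $d$ and using (3), we also get
$$\sum(\kappa_i^+)^2\le\frac{n-1}{r_0^2}.$$
These sums have $N-1$ terms. Cauchy–Schwarz gives $n\le N$, a contradiction. ∎

**Corollary 8.** Let $0\le u\le A$ solve (2) in $\mathbb R^N$, with bounded gradient. Let $V$ be a crossing solution of $(R_n)$, $n>N$, that starts above the height $A$. Then $\sup|\nabla u|/\phi_V(u)\neq1$.

*Proof.* We have $\phi_V\ge c>0$ on $[0,A]$. Since $u\ge0$ and $\nabla u$ is uniformly continuous, there is $t_0>0$ such that $|\nabla u|\le c/2$ wherever $u\le2t_0$. Apply Lemma 7 to $w=V^{-1}(u)$ in $\{u>t_0\}$. ∎

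Next we consider contact at the top of the barrier.

**Lemma 9.** Let $u$ solve (2) near $0$, with $u\le a=u(0)$ and $|\nabla u|\le\phi_a^n(u)$, where $n\ge N$. Then $n=N$, and near $0$,
$$u(x)\ge U_a^n(|x|),\qquad|\nabla u(x)|\le g(|x|). \tag{6}$$
In case (P), moreover, $D^2u(0)<0$.

*Proof.* The function $w=(U_a^n)^{-1}(u)$ satisfies $|\nabla w|\le1$ where it is positive. So $w\le|x|$. Since $g$ increases near $0$, (6) follows.

In case (L), the divergence theorem gives
$$\int_{B_r}f(u,|\nabla u|)\le|\partial B_r|\,g(r)^{m-1}.$$
Letting $r\to0$ yields $1/N\le1/n$.

In case (P), (6) gives $D^2u(0)\ge-\frac{f(a,0)}{\beta n}I$, while $\mathcal M(D^2u(0))=-f(a,0)$. By strict ellipticity, $n=N$ and the two matrices are equal. ∎

**Proposition 10.** Suppose that every $U_a$ crosses, and that $\min_{[0,A]}\phi_a\to\infty$ as $a\to\infty$, for each $A>0$. Then $0$ is the only bounded nonnegative entire solution of (2) with bounded gradient.

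*Proof.* Suppose $A=\sup u>0$. Choose $a_1>A$ with $\min_{[0,A]}\phi_{a_1}>\sup|\nabla u|$. By Lemma 5, we can fix $n>N$ such that this inequality holds for $\phi_{a_1}^n$ and $U_a^n$ crosses for all $a\in[A,a_1]$.

The function $a\mapsto\sup|\nabla u|/\phi_a^n(u)$ is continuous on $(A,a_1]$ and is less than $1$ at $a_1$. By Corollary 8 it never equals $1$. Letting $a\downarrow A$, we obtain $|\nabla u|\le\phi_A^n(u)$.

A limit of translates of $u$ attains the value $A$ and satisfies the same inequality. This contradicts Lemma 9. ∎

## 4. The radial threshold

In this section $f=t^p+Mg^q$ and $U=U_1$. By scaling, $\phi_a(t)=a^{1+1/\gamma}\phi_1(t/a)$.

Let a dot denote $d/d\tau$, where $\tau=\log r$. Set
$$Y=\frac g{U^{1+1/\gamma}},\qquad Z=\frac{rg}U,\qquad X=\frac ZY=rU^{1/\gamma},\qquad h(Y)=Y^{-m}+MY^{q-m}.$$
By $(R_N)$, the quantity $S=rU''/g$ satisfies $(m-1)\theta(S)=\beta(N-1)-Zh(Y)$. We obtain a locally Lipschitz autonomous system in the quadrant $Y,Z>0$:
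$$\frac{\dot Y}Y=J:=\Big(1+\frac1\gamma\Big)Z-S,\qquad \frac{\dot Z}Z=1+Z-S=J-\frac{Z-\gamma}\gamma. \tag{7}$$
Also $\dot X/X=1-Z/\gamma$. The function $J$ is strictly increasing in $h$ and has the sign of
$$G=h(Y)-h_*+\beta(N-1)\Big(\frac1\gamma-\frac1Z\Big),\qquad h_*=\frac{(m-1)\alpha(k-\gamma)}\gamma .$$
The equilibria are the points with $Z=\gamma$ and $h(Y)=h_*$.

As $r\to0$, we have $X,Y,Z\to0$, $Z\sim\beta NY^m$ and $J\to1/(m-1)$. If $U$ crosses, then $Y,Z\to\infty$ at its zero. We say that the orbit *returns* if it passes downwards through the line $Z=\gamma$.

**Lemma 11.** One of the following holds.

* (A) The orbit returns or converges to an equilibrium. Then $U$ is a ground state, $X\not\to0$ at infinity, and the closure of the orbit contains a point with $Z=\gamma$ and $h(Y)\le h_*$.
* (B) $G>0$ along the whole orbit and $Y\to\infty$. Then either $U$ crosses, or $k\ge\gamma$ and $Z\to k$. In the latter case, if $k>\gamma$, then $r^kU$ has a finite positive limit.

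*Proof.* At a zero of $Z-\gamma$, the derivative $\dot Z$ has the sign of $G$. At a zero of $G$, the derivative $\dot G$ has the sign of $\gamma-Z$. The two functions never vanish together on the orbit. So the signs of $(Z-\gamma,G)$ run through an initial part of the list
$$(-,+),\quad(+,+),\quad(+,-),$$
and the last state can be left only by returning.

Suppose the orbit returns, at $X=X_2$. There $G<0$, so $h<h_*$. In the $(X,Z)$-plane, the orbit so far consists of a lower arc on which $X$ increases and an upper arc on which $X$ decreases. The compact region between these arcs in $\{X\ge X_2\}$ is positively invariant, since $\dot X\ge0$ on its left side. This gives (A).

Otherwise $X$ and $Y$ are eventually monotone. Suppose $Y$ is bounded. Then $U$ does not cross. Either $X$ and $Y$ increase with $XY<\gamma$, or eventually $X$ decreases with $XY>\gamma$. In both cases the orbit converges inside the open quadrant, necessarily to an equilibrium.

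Finally, suppose $Y$ is unbounded. Then $G>0$ throughout and $h(Y)\to0$. Assume $U$ does not cross. Then $Z$ is bounded, since otherwise $\dot Z\ge Z^2/2$ from some time on, and $Z$ would blow up. Hence $X\to0$, so $Z>\gamma$ eventually, and
$$\dot Z=Z\big(Z-k+O(|h(Y)|)\big).$$
A bounded solution with $Z>\gamma$ must tend to $k$. If $k>\gamma$, then $h(Y)$ decays exponentially in $\tau$. Integrating the last equation from $+\infty$ shows that $Z-k$ does too. Thus $\log(r^kU)$ converges. ∎

Call $U$ *fast* if $k>\gamma$ and $r^kU$ has a finite positive limit. Then (B) holds and $Z\to k$.

If $U$ is fast or crosses, its orbit is a graph $Z=Z_1(Y)$ over $(0,\infty)$. There is $Y_0$ such that $Z_1-\gamma$ has the sign of $Y-Y_0$.

We need one more observation. Let $k>\gamma$. Near $(h,Z)=(0,k)$, orbits satisfy
$$Y\frac{dZ}{dY}=Z\Big(1-\frac{Z-\gamma}{\gamma J}\Big).$$
The right side is smooth there and strictly increasing in $h$. It is also strictly increasing in $Z$: at $h=0$ it equals $Z(Z-k)/J$, and $J=k/\gamma-1>0$ at $(0,k)$. Consequently:

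**(S)** Let $Z_1,Z_2$ be orbits for functions $h_1,h_2$ that tend to $0$ at infinity. Suppose $Z_2\ge Z_1$ and $h_2\ge h_1$ for large $Y$, with one of the two inequalities strict. Then $Z_1$ and $Z_2$ cannot both tend to $k$, since their difference would eventually be strictly increasing.

**Lemma 12.** If $U$ crosses or is fast for $M=M_1$, then it crosses for every $M_2>M_1$.

*Proof.* Let $h_i$ correspond to $M_i$, and let $Z_1,Y_0$ correspond to $M_1$. Since $G>0$ on the graph of $Z_1$, we have $h_2>h_1>h_*$ on $(0,Y_0]$.

Suppose first that $h_2>h_1(Y_0)$ on $[Y_0,\infty)$. Then $h_2>h_*$ everywhere. Letting $Y\to\infty$ also gives $0\ge h_1(Y_0)>h_*$, so $k<\gamma$. By Lemma 11, the solution for $M_2$ crosses.

Otherwise, let $\rho>1$ be the least number with $h_2(\rho Y_0)=h_1(Y_0)$. In the system for $M_2$, use $Y/\rho$ as the new variable $Y$. This replaces $h_2$ by $\tilde h(Y)=h_2(\rho Y)$, and $\tilde h>h_*$ on $(0,Y_0]$. The difference
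$$\tilde h-h_1=Y^{-m}\big(\rho^{-m}-1+CY^q\big)$$
vanishes at $Y_0$. It therefore has the sign of $Y-Y_0$, which is the sign of $Z_1-\gamma$. So, at points of the graph of $Z_1$, the new flow satisfies
$$\frac d{d\tau}\log\frac Z{Z_1(Y)}=(\tilde J-J_1)\frac{Z_1-\gamma}{\gamma J_1}\ge0 .$$
Since the vector field is locally Lipschitz, the set $\{Z\ge Z_1(Y)\}$ is positively invariant. The new orbit starts in this set, because $Z\sim\beta N\rho^mY^m$ along it.

Points of this set with $Z=\gamma$ have $Y\le Y_0$, and hence $\tilde h>h_*$. So (A) is impossible. The limit $Z\to k$ is also impossible: either $Z_1\to\infty$, or (S) applies. Hence the solution crosses. ∎

**Proposition 13.** There is $M^*\in\mathbb R$ such that $U$ crosses exactly when $M>M^*$. If $k>\gamma$, then $U$ is fast exactly when $M=M^*$. In that case, for every $r_1>0$, $U$ is a limit in $C^1_{\rm loc}[r_1,\infty)$ of crossing solutions of equations $(R_n)$ with $n>N$.

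*Proof.* The set of $M$ for which $U$ crosses is open by Lemma 5, nonempty by Lemma 6, and closed under increasing $M$ by Lemma 12. If $U$ crosses, then $G>0$ at $Y=1$, so $1+M>h_*-\beta(N-1)/\gamma$. The set is therefore an interval $(M^*,\infty)$ with $M^*$ finite.

Let $k>\gamma$ and $M=M^*$. Returning is a transversal condition, hence open in $M$. So the orbit does not return.

Suppose it converges to an equilibrium. There $h=h_*>0$, so
$$Yh'=-(m-q)h-qY^{-m}<0.$$
Also $S=\gamma+1>0$, so the system is smooth nearby. In the coordinates $(\log X,Z)$, its linearization has first row $(0,-1/\gamma)$ and a positive lower left entry. The determinant is therefore positive. Nonreal eigenvalues would make the orbit spiral and return, and two positive eigenvalues would prevent convergence. So the equilibrium is a hyperbolic sink. Then $U$ is a ground state for all nearby $M$, a contradiction.

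By Lemma 11, $U$ is fast. By Lemma 12, it cannot be fast for any $M<M^*$.

For the last claim, fix $r_2>r_1$ at which $Z>\gamma$. Perturb the data at $r_2$ by increasing $Z$ slightly and keeping $Y$ fixed. The new orbit stays above the graph of $Z_1$. Hence, from $r_2$ on, $G>0$ and $Z>Z_1(Y)>\gamma$, and the orbit cannot converge to an equilibrium. If the solution did not cross, the proof of Lemma 11 would give $Y\to\infty$ and $Z\to k$, contrary to (S). So it crosses. By Lemma 5, it still crosses when $n$ is increased slightly. ∎

## 5. The Liouville theorems

**Proof of Theorem 1, parts 1 and 2.** If $M\le M^*$, then $U(|x|)$ is a positive entire solution.

Let $M>M^*$. By scaling, the hypotheses of Proposition 10 hold. Put $\mathfrak m[u]=u^{1/\gamma}+|\nabla u|^{1/(\gamma+1)}$.

Suppose part 2 fails. The doubling lemma [PQS, Lemma 5.1] gives solutions $u_j$ and points $x_j$ with the following property. If $\rho_j=\mathfrak m[u_j](x_j)$, then $u_j$ is defined on $B_{j/\rho_j}(x_j)$ and $\mathfrak m[u_j]\le2\rho_j$ there. The functions $\rho_j^{-\gamma}u_j(x_j+\cdot/\rho_j)$ subconverge to a nonnegative entire solution with $\mathfrak m\le2$ and $\mathfrak m(0)=1$. This contradicts Proposition 10.

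Thus part 2 holds. Applying it on large balls excludes positive entire solutions. ∎

**Proof of Theorem 4.** (a) As $\rho\to\infty$,
$$\rho^{-\gamma p}f(\rho^\gamma t,\rho^{\gamma+1}g)\to t^p+Mg^q$$
locally uniformly on $[0,\infty)^2$. Let $u$ be a positive entire solution. If $\mathfrak m[u]$ were unbounded, the preceding argument would apply with $\rho_j\to\infty$ and give the same contradiction. So $u$ and $\nabla u$ are bounded.

By Lemma 5, $a^{-1}U_a(a^{-1/\gamma}\,\cdot)$ converges as $a\to\infty$ to the crossing solution of (1). Hence, for each $A$ and all large $a$, $U_a$ crosses and $\min_{[0,A]}\phi_a\ge ca^{1+1/\gamma}$. By Proposition 10, some $U_a$ must be a ground state.

(b) Under these hypotheses, [FSZ, Theorem 1.1] states that every positive entire solution $u$ has bounded gradient. Testing the equation with cutoff functions bounds $\int_{B_1(x)}u^p$ uniformly in $x$. So $u$ is bounded too.

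Take $L>1+\sup|\nabla u|$. Choose a nondecreasing $\chi\in C^1(0,\infty)$ with $\chi=Mg^s$ on $[0,L]$ and $Mg^{\min(s,m)}\le\chi\le C_Lg^m$ on $[1,\infty)$. Then $u$ solves (2) with $f=t^p+\chi(g)$, which satisfies (F).

Since $(1+1/\gamma)\min(s,m)>p$, Lemma 6 applies for $a\ge a_0$, with $a_0$ independent of $L$. Proposition 10 then gives a ground state $U_a$ of the modified equation, with $a<a_0$.

Choose $L$ so that $ML^s>Na_0^p$. At any radius where $g(r)=\max_{[0,r]}g\ge L$, integration gives $Ng^{m-1}/r\le a^p+\chi(g)$. Hence $(g^{m-1})'\ge\chi(g)/N-a^p>0$ there. So if $g$ reached $L$ it would increase from then on, which is impossible for a ground state. Thus $g<L$, and $U_a$ solves the original equation. ∎

## 6. Classification at the threshold

We first prove a rigidity property of the fundamental solution.

**Lemma 14.** Let $k>0$, and let $b\ge0$ be $1$-Lipschitz on $\mathbb R^N$, with $Q(b^{-k})=0$ in $\{b>0\}$. If $b(x_0)>0$ and $|\nabla b(x_0)|=1$, then $b(x)=|x-z|$ for some $z$.

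*Proof.* Near $x_0$, the function $b$ is $C^2$ and
$$F_e(T)=0,\qquad T=(k+1)\frac{\nabla b\otimes\nabla b}b-D^2b,\qquad e=\frac{\nabla b}{|\nabla b|}.$$
Put $\zeta=(1-|\nabla b|^2)/2\ge0$. Let a smooth function $\varphi$ touch $\zeta$ strictly from below at a point $\bar x$ near $x_0$. Put $\varepsilon=\zeta(\bar x)+|\nabla\zeta(\bar x)|$. The constants multiplying $\varepsilon$ below do not depend on $\varphi$ or $\bar x$.

Since $\nabla\zeta=-D^2b\,\nabla b$, there is a frame with first vector $e$ in which, at $\bar x$,
$$D^2b=\operatorname{diag}(0,\kappa_2,\dots,\kappa_N)+O(\varepsilon),\qquad T=\operatorname{diag}(t_1,\dots,t_N)+O(\varepsilon),$$
with $t_1=(k+1)/b$ and $t_i=-\kappa_i$ for $i\ge2$. The equation and the definition of $k$ give
$$\sum\kappa_i^+\ge\frac{N-1}b-C\varepsilon. \tag{8}$$

As $d\downarrow0$, the function
$$\frac{b(x+d\xi)-b(x)}d-\frac{|\xi|^2}2+\varphi(x)$$
converges locally uniformly to $\frac12-\zeta+\varphi-\frac12|\xi-\nabla b|^2$. It therefore has local maxima $(x,\xi)\to(\bar x,\nabla b(\bar x))$. Put $y=x+d\xi$.

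The first-order conditions give $\nabla b(y)=\xi$ and $\nabla b(x)=\xi+d\nabla\varphi(x)$. Varying $y$ in a direction $\eta$ and $x$ in the direction $(I-dD^2b(x))\eta$ gives
$$D^2b(y)\le D^2b(x)-d\,(D^2b(x))^2-d\,D^2\varphi(x)+O(d^2)I.$$
Therefore, with the right side evaluated at $\bar x$,
$$\frac{T(y)-T(x)}d\ge D^2\varphi+(D^2b)^2-\frac{k+1}{b^2}\,e\otimes e-(C\varepsilon+o(1))I. \tag{9}$$

We now choose uniformly positive, bounded matrices $A_d$ with
$$\operatorname{tr}\big(A_d(T(y)-T(x))\big)\le d\,(C\varepsilon+o(1)).$$
In case (L), take $A_d=I+(m-2)e(x)\otimes e(x)$. In case (P), $\mathcal M(W)$ is the maximum or the minimum of $\operatorname{tr}(AW)$ over symmetric $A$ with spectrum between $\alpha$ and $\beta$. Take $A_d$ optimal for $T(x)$ if it is a maximum, and optimal for $T(y)$ if it is a minimum.

Let $A$ be a subsequential limit of $A_d$. We claim that
$$A_{11}=(m-1)\alpha+O(\varepsilon),\qquad A_{ii}\kappa_i^2\ge\beta(\kappa_i^+)^2-C\varepsilon\quad(i\ge2).$$
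This is clear in case (L). In case (P), $\operatorname{tr}(AT)=\mathcal M(T)=0$ at $\bar x$, so $\sum_i(A_{ii}t_i-\theta(t_i))=O(\varepsilon)$. All terms of this sum have the same sign. So each is $O(\varepsilon)$, and the claim follows.

Take the trace of (9) against $A_d$, let $d\to0$, and use (8). We obtain
$$\operatorname{tr}(AD^2\varphi)+\beta\sum_{i\ge2}\Big(\kappa_i^+-\frac1b\Big)^2\le C(\zeta+|\nabla\zeta|)\qquad\text{at }\bar x. \tag{10}$$
Thus $\zeta\ge0$ satisfies $\mathcal M^-(D^2\zeta)-C|\nabla\zeta|-C\zeta\le0$ in the viscosity sense, for suitable ellipticity constants. Since $\zeta(x_0)=0$, the strong maximum principle gives $\zeta=0$ near $x_0$. By connectedness, $\zeta=0$ on the component $D$ of $\{b>0\}$ containing $x_0$.

Taking $\varphi=-|x-\bar x|^4$ in (10) now gives $\kappa_i=1/b$. So $D^2(b^2/2)=I$ and $|\nabla b|=1$ in $D$, which means $b=|x-z|$ there. Since $b=0$ on $\partial D$, we conclude that $D=\mathbb R^N\setminus\{z\}$. ∎

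**Proof of Theorem 1, part 3.** The first assertion is contained in Proposition 13. Let $k>\gamma$ and $M=M^*$. Then, for some $c_0>0$,
$$U\sim c_0r^{-k},\qquad g\sim kc_0r^{-k-1}\qquad(r\to\infty). \tag{11}$$
Along $U$, the variable $Y$ increases strictly from $0$ to $\infty$. Hence, for each $t>0$, the map $a\mapsto\phi_a(t)$ is an increasing bijection from $[t,\infty)$ to $[0,\infty)$.

For a positive entire solution $u$, we can thus define a continuous function $P\ge u$ by
$$|\nabla u(x)|=\phi_{P(x)}(u(x)).$$
Under scaling, $P$ transforms like $u$. On any ball where $P\le1$, the function $w=U^{-1}(u)$ is $1$-Lipschitz, and $u$ and $|\nabla u|$ are bounded by fixed constants.

**Step 1. On every closed ball, $P$ attains its maximum on the boundary.**

Suppose instead that $\max_{\partial B}P<a_0<\max_{\bar B}P<a_1$. Consider the condition
$$u(x)<a\quad\text{and}\quad|\nabla u(x)|<\phi_a^n(u(x)).$$
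For $n=N$ it says $P(x)<a$. Since $\min_{\bar B}u>0$, Lemma 5 lets us fix $n>N$ with three properties. The condition holds on $\partial B$ for all $a\in[a_0,a_1]$. It holds on $\bar B$ for $a=a_1$. It fails somewhere for $a=a_0$.

Take the largest $a\in[a_0,a_1]$ for which it fails somewhere in $\bar B$. The non-strict inequalities then hold on $\bar B$. Lemma 9 gives $u<a$, so $\max|\nabla u|/\phi_a^n(u)=1$. This contradicts Lemma 7.

**Step 2. If $u$ and $\nabla u$ are bounded, then $P\le\sup u$.**

By scaling, it suffices to show that $A=\sup u<1$ implies $P\le1$. Fix $r_1>0$ with $U(r_1)>A$. Let $V$ be a crossing approximation of $U$ from Proposition 13, with $V(r_1)>A$.

For $\rho\ge1$, the solutions $\rho^\gamma V(\rho\,\cdot)$ have slope functions $\rho^{\gamma+1}\phi_V(\rho^{-\gamma}t)$. These tend to infinity uniformly on $[0,A]$ as $\rho\to\infty$. By Corollary 8 and continuity in $\rho$, we get $|\nabla u|<\phi_V(u)$. Now let $V\to U$.

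**Step 3. If $P\le1$ in $\mathbb R^N$ and $u(0)=1$, then $u=U(|x|)$.**

Since $w\le|x|$, we have $u\ge U(|x|)$ everywhere. By Lemma 9, near $0$ we have $|\nabla u|\le g(|x|)$, and both $u$ and $U$ solve $-\beta\Delta_mv=v^p+M|\nabla v|^q$.

Put $\eta=1+\partial_ru/g\in[0,2]$. From $1-\eta\le|\nabla u|/g\le1$ we get
$$g^{m-1}+|\nabla u|^{m-2}\partial_ru\ge c\,g^{m-1}\eta,\qquad 0\le g^q-|\nabla u|^q\le Cg^q\eta .$$
Subtract the two equations, integrate over $B_r$, and use $u\ge U$. This gives
$$g(r)^{m-1}\int_{\partial B_r}\eta\le C\int_{B_r}g^q\eta .$$
Let $E(r)$ be the supremum of the means of $\eta$ over $\partial B_s$ for $0<s\le r$. Since $g^{m-1}\sim cr$, we obtain $E(r)\le Cg(r)^qE(r)$. Thus $E(r)=0$ for small $r$, and $u=U$ near $0$.

At any other point where $u=U$, the two gradients agree and are nonzero. Near such a point, $u-U\ge0$ solves a linear uniformly elliptic equation with bounded coefficients, so it vanishes identically. By connectedness, $u\equiv U$.

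**Step 4. There are $\delta>0$ and $L\ge43$, independent of $u$, with the following property. If $P\le1$ on $B_{Lw(y)}(y)$, $P(y)\ge1-\delta$ and $w(y)\ge L$, then**
$$w(x)\ge\tfrac32w(y)\qquad\text{for }3w(y)\le|x-y|\le42w(y). \tag{12}$$

Suppose not. Then there are solutions $u_j$ violating (12) at $y=0$, with $s_j=w_j(0)\to\infty$, $P_j(0)\to1$ and $P_j\le1$ on $B_{js_j}$. The functions $w_j(s_jx)/s_j$ subconverge to a $1$-Lipschitz function $b\ge0$ with $b(0)=1$.

By (11), the functions $v_j=c_0^{-1}s_j^ku_j(s_jx)$ converge to $b^{-k}$ locally uniformly in $\{b>0\}$, with locally bounded gradients. On compact subsets of $\{b>0\}$,
$$|Qv_j|\le C\big(s_j^{\,m-k(p-m+1)}+s_j^{\,1-(k+1)(q-m+1)}\big)\to0,$$
because $k>\gamma$ and $(\gamma+1)(q-m+1)=1$. So the convergence holds in $C^1_{\rm loc}$, and $Q(b^{-k})=0$.

Since $P_j(0)\to1$, (11) gives $|\nabla b(0)|=1$. By Lemma 14, $b=|x-z|$ with $|z|=1$. Thus $b\ge2$ for $|x|\ge3$, and (12) holds for large $j$, a contradiction.

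*Iteration.* Suppose $y_0$ satisfies the hypotheses of Step 4. Given $y_i$, put $d_i=w(y_i)$. By Step 1, choose $y_{i+1}\in\partial B_{3d_i}(y_i)$ with $P(y_{i+1})\ge P(y_i)$. As long as $P\le1$ on the balls $B_{Ld_i}(y_i)$, Step 4 and the Lipschitz bound give
$$\tfrac32d_i\le d_{i+1}\le4d_i,\qquad|y_i-y_0|\le6d_i. \tag{13}$$

**Step 5. The conclusion holds if $P$ is bounded.**

In this case $u$ and $\nabla u$ are bounded. Normalize $\sup u=1$, so that $P\le1$ by Step 2. Choose $x_j$ with $u(x_j)\to1$. By Step 3, $u(x_j+\cdot)$ subconverges to $U$. So, for some $j$, we have $P(x_j)\ge1-\delta$ and $w>L$ on $\partial B_{2L}(x_j)$.

Step 1 gives a starting point $y_0$ on this sphere, and the iteration continues indefinitely. By (12) and (13), $w\ge\frac32d_i$ on the annulus $9d_i\le|x-y_0|\le36d_i$. These annuli cover the exterior of a ball, and $d_i\to\infty$. Hence $u\to0$ at infinity. So $u$ attains its supremum, and Step 3 applies.

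**Step 6. $P$ is bounded.**

We first show that
$$u(x)\ge c(1+|x|)^{-k}. \tag{14}$$
Put $\sigma=(k+1)(q-m+1)-1>0$ and $\psi=\epsilon(r^{-k}+r^{-k-\sigma})$. For $r\ge1$ and small $\epsilon$,
$$Q\psi\ge c\,\epsilon^{m-1}r^{-(k+1)q}>|M||\nabla\psi|^q,$$
and $\psi\le u$ on $\partial B_1$. If $u-\psi$ were negative somewhere in $\{r>1\}$, it would have a negative interior minimum. At that point $\nabla u=\nabla\psi\neq0$ and $Qu\ge Q\psi>|M||\nabla u|^q$, contrary to (1). This proves (14).

Suppose $P$ is unbounded. Put
$$\mu=\tfrac12\Big(\frac1\gamma-\frac1k\Big)>0,\qquad R(x)=(1+|x|)P(x)^{-\mu}.$$
For each $j$ there is a point $x_j$ such that
$$P(x_j)\ge j,\qquad P\le a_j:=(1+1/j)P(x_j)\quad\text{on }B_{R(x_j)}(x_j).$$
Indeed, start at any point with $P\ge j$, and move to a violating point whenever there is one. Along this process $P$ grows geometrically, while each move multiplies $1+|x|$ by at most $1+P^{-\mu}$. The points therefore stay in a bounded set, and the process stops because $P$ is continuous.

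Let $u_j=a_j^{-1}u(x_j+a_j^{-1/\gamma}\,\cdot)$ and $R_j=a_j^{1/\gamma}R(x_j)\to\infty$. Then $P_j\le1$ on $B_{R_j}$ and $P_j(0)\to1$. By (11) and (14),
$$\omega_j:=\sup_{B_{R_j}}w_j\le Ca_j^{1/k}(1+|x_j|)\le Ca_j^{-\mu}R_j=o(R_j).$$

For large $j$ along a subsequence, we find a point $y_0$ with $|y_0|\le C$, $w_j(y_0)\ge L$ and $P_j(y_0)\ge1-\delta$. If $w_j(0)\ge L$ along a subsequence, take $y_0=0$. Otherwise $u_j$ subconverges to a positive entire solution with $P\le1$, which tends to $0$ at infinity by Step 5. Then $w_j>L$ on a fixed sphere about $0$, and Step 1 provides $y_0$ on that sphere.

Fix such a $j$ with $|y_0|+(6+L)\omega_j<R_j$, and run the iteration for $u_j$. By (13) and induction, every ball $B_{Ld_i}(y_i)$ lies in $B_{R_j}$. So the iteration never stops and $d_i\to\infty$. This contradicts $d_i\le\omega_j$.

Steps 5 and 6 complete the proof. ∎
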